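\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{corollaryC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
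\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sz}{\mathsf{s}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\es}{\mathsf{e}}
\newcommand{\e}{\epsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Abelian varieties with small Seshadri constants come from Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

The purpose of this paper is to find out what it takes for an abelian variety of large dimension to have little local positivity. K\"uronya and Lozovanu \cite{KL} showed that the Seshadri constant of an ample line bundle is the size of the largest inverted standard simplex in its infinitesimal Newton--Okounkov bodies; the finer shape of these bodies is studied in \cite{FL}. One would like to go further and recover the global structure of a variety from such local data. We prove a result of this kind: if the simplex has bounded size, then an abelian variety of Picard number one is a quotient of a Jacobian of comparable dimension.

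Let $A$ be a complex abelian variety of dimension $g$, and $L$ an ample line bundle on $A$. The Seshadri constant $\e(L)$ does not depend on the point. It is at least $1$, and Nakamaye \cite{Nak} proved that equality forces an elliptic curve to split off. Building on the work of Buser and Sarnak \cite{BS} on lengths of periods, Lazarsfeld \cite{Laz} showed that the Seshadri constant of a very general principal polarization grows linearly with $g$, whereas that of a Jacobian is at most $\sqrt g$. If the curve is a $d$-sheeted cover of the line, then the Seshadri constant of its Jacobian is less than $d$, whatever the genus. Bauer \cite{Bau} obtained analogous estimates for other polarizations and for Prym varieties.

These results say that curves of small genus produce small Seshadri constants, and it is natural to ask for a converse. Debarre \cite{Deb} conjectured one at the bottom of the range: an indecomposable principally polarized abelian variety of dimension at least four with $\e<2$ should be a hyperelliptic Jacobian (see \cite{Loz,Alv} for related work). Our main theorem is a converse that holds for an arbitrary bound on the Seshadri constant, and for polarizations of any type.

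\begin{theoremA}(Theorem~\ref{thm:main})
For every $\kappa>1$ there is a constant $K=K(\kappa)$ with the following property. Let $A$ be a simple abelian variety of dimension $g$ and Picard number $\rho$, and let $L$ be an ample line bundle on $A$ with
\[
\rho\cdot\e(L)^2<\kappa .
\]
Then there is a smooth projective curve $C$ such that
\begin{enumerate}
\item $A$ is a quotient of the Jacobian $JC$, and the genus of $C$ is at most $Kg$;
\item $C\times C$ contains an irreducible curve $B$, different from the diagonal $\Delta$ and finite of degree at most $K$ over each factor, with $B\cdot\Delta\geq g/K$;
\item the theta divisor of $JC$ has Seshadri constant at most $K$.
\end{enumerate}
\end{theoremA}

A curve whose Jacobian dominates $A$ has genus at least $g$, so the order of growth in (1) is the best possible. Parts (2) and (3) say that $C$ is itself very special. In Lazarsfeld's example the small Seshadri constant is due to the curve of pairs of points lying in one fibre of $C\to\PP^1$, which is a correspondence of bounded degree with about $2g$ fixed points. According to the theorem, a correspondence of this type is always present.

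Read backwards, Theorem~A gives a lower bound on local positivity that involves neither the degree nor the type of the polarization. We use the notation $\Delta^{-1}_\xi$ and $\widetilde\Delta_{Y_\bullet}(L)$ of \cite{KL} for inverted standard simplices and infinitesimal Newton--Okounkov bodies.

\begin{corollaryB}(Corollary~\ref{cor:bodies})
Let $A$ be an abelian variety of dimension $g$ and Picard number one, and let $\xi>1$. If every curve in $A$ has geometric genus greater than $K(\xi^2)\,g$, then $\Delta^{-1}_\xi\subseteq\widetilde\Delta_{Y_\bullet}(L)$ for every ample $L$ and every infinitesimal flag $Y_\bullet$. In particular, $kL$ separates $s$-jets whenever $k\xi>g+s$.
\end{corollaryB}

It also follows that bounded Seshadri constants occupy a very small part of the moduli space, whose dimension is $g(g+1)/2$.

\begin{corollaryC}(Corollary~\ref{cor:moduli})
An irreducible family of polarized abelian varieties of dimension $g$ whose very general member is simple and satisfies $\rho\cdot\e^2<\kappa$ has at most $3K(\kappa)\,g$ moduli.
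\end{corollaryC}

The hypothesis of Theorem~A provides a curve $\Gamma$ whose degree is comparable to its multiplicity $m$ at the origin. The difficulty is that $m$ may be much larger than $g$, and that nothing is known about the genus of $\Gamma$. The curve $C$ therefore has to be constructed, and this is done in two steps.

First, we glue the Poincar\'e bundle on $\Gamma\times\Gamma$ to the trivial bundle along the fibres over the origin. The resulting bundle of rank two is unstable by Bogomolov's theorem \cite{Bog}, which we use in the manner of Reider \cite{Rei}. This yields a family of divisors on $\Gamma$ with only $O(m/g)$ points each, whose classes lie in a $g$-dimensional abelian subvariety of $J\Gamma$.

Second, we regard these divisors as functions on the set of generic points of $\Gamma$, which is a homogeneous space for the automorphism group of an algebraically closed function field. We show that a suitable weak limit of such functions has a large stabilizer. The fixed field of this stabilizer gives $C$. The model for this step is the idempotent theorem of Cohen \cite{Coh} and Host \cite{Hos}, and the idea of choosing a minimal weak limit comes from the proofs in \cite{IA,Hos}. In place of a Fourier algebra norm we have the height pairing. We exploit it through Mumford's observation \cite{Mum} that distinct points of a curve make an almost obtuse angle, together with truncation arguments familiar from potential theory \cite{BD}.

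The method has its limits. Since we argue by compactness, we obtain no explicit value of $K(\kappa)$. The conclusion concerns $A$ only up to isogeny, and it does not imply Debarre's conjecture. We do not know whether the factor $\rho$ can be dropped from the hypothesis.

The paper is organized as follows. Section~1 collects what we need about Seshadri constants and about heights of generic points. The divisors of small degree are constructed in Section~2, and their weak limits are studied in Section~3. Section~4 contains the proof of Theorem~A. The corollaries and two examples appear in Section~5.

\section{Notation and preliminaries}

\subsection{Notation}

We work over $\CC$. Abstract curves are smooth, connected and projective, and $g(C)$ is the genus of $C$; the letter $g$ alone always means $\dim A$. For real functions we write $f\wedge f'$ and $f\vee f'$ for the minimum and the maximum, and $f^\pm=(\pm f)\vee0$.

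\subsection{Seshadri constants}

For an ample line bundle $L$ on an abelian variety $A$ one has
\[
\e(L)=\inf\frac{\deg\varphi^*L}{\deg\varphi^{-1}(0)} ,
\]
where $\varphi\colon\Gamma\to A$ runs over the non-constant maps from curves whose image contains $0$, and $\varphi^{-1}(0)$ is the scheme-theoretic fibre. Indeed, $\deg\varphi^{-1}(0)$ is the multiplicity of the image at $0$ times the degree of $\varphi$ onto its image. We will use that $\e(L)\geq1$ (see \cite[Section~5.3]{PAG}).

\subsection{Generic points and heights}

Let $\KK_0$ be the function field of a curve, $\KK$ an algebraic closure of $\KK_0$, and $G=\Aut(\KK/\CC)$. For a curve $C$ put
\[
\Omega_C=C(\KK)\setminus C(\CC).
\]
The elements of $\Omega_C$ are the embeddings of $\CC(C)$ into $\KK$, so $G$ acts transitively on $\Omega_C$. Any finitely many such points are defined over a finite extension $\CC(T)$ of $\KK_0$, and then become finite morphisms $T\to C$. The numbers
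\[
h(p)=\frac{\deg p}{[\CC(T):\KK_0]},\qquad
i(p,p')=\frac{\deg\,(p,p')^*\sO_{C\times C}(\Delta)}{[\CC(T):\KK_0]}
\]
do not depend on $T$, and $i(p,p')\geq0$ if $p\neq p'$. An element $\sigma\in G$ multiplies both of them by $\chi(\sigma)=[F:\sigma\KK_0]/[F:\KK_0]$, where $F$ is any common finite extension of $\KK_0$ and $\sigma\KK_0$. The map $\chi\colon G\to\QQ_{>0}$ is a homomorphism.

A \emph{function on $\Omega_C$} will always be real-valued and finitely supported, and we identify a point with its characteristic function. We set
\[
|f|_1=\sum_p|f(p)|,\qquad |f|_h=\sum_p|f(p)|\,h(p).
\]
The \emph{height pairing} is defined by
\[
E(p,p')=h(p)+h(p')-i(p,p').
\]
We extend $i$ and $E$ bilinearly, and write $E(f)=E(f,f)$.

The pairing has a cohomological description. Give $H^1(T,\RR)$ the Hodge inner product divided by $[\CC(T):\KK_0]$, and let $\sH$ be the direct limit of these spaces over all $T$. The group $G$ acts on $\sH$, multiplying the inner product by $\chi$. A function $f$ defines a linear map $f^*=\sum f(p)\,p^*\colon H^1(C,\RR)\to\sH$. Push-forward is adjoint to pull-back for the Hodge inner products, so the Lefschetz trace formula shows that $E(f,f')$ is the Hilbert--Schmidt product of $f^*$ and $f'^*$.

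\begin{lemma}\label{lem:pairing}
The form $E$ is positive semidefinite, and $E(p)=2g(C)\,h(p)$. Moreover,
\begin{enumerate}
\item if $f,f'\geq0$ have disjoint supports, then $i(f,f')\geq0$ and
\[
E(f,f')=|f|_1|f'|_h+|f|_h|f'|_1-i(f,f');
\]
\item $E(|f|)\leq E(f)+4|f|_1|f|_h$ for every $f$;
\item if $f\geq0$, then $E(f)\leq2g(C)\sum_pf(p)^2h(p)+2|f|_1|f|_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence follows from the cohomological description, and (1) from the definitions. For (2), apply (1) to $E(|f|)-E(f)=4E(f^+,f^-)$. For (3), use $E(p,p')\leq h(p)+h(p')$ when $p\neq p'$.
\end{proof}

\subsection{Correspondences}

By a \emph{correspondence} between curves $C$ and $C'$ we mean an $\RR$-divisor $U$ on $C\times C'$ none of whose components is a fibre of a projection. The irreducible correspondences are in bijection with the $G$-orbits in $\Omega_C\times\Omega_{C'}$. We may therefore view $U$ as a $G$-invariant function $U(t,p)$ that is non-zero on finitely many orbits.

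\begin{lemma}[Transposition]\label{lem:transpose}
Let $U$ be a correspondence, $t\in\Omega_C$ and $p\in\Omega_{C'}$. Then
\[
|U(t,\cdot)|_h=h(t)\,|U(\cdot,p)|_1,\qquad
|U(\cdot,p)|_h=h(p)\,|U(t,\cdot)|_1,\qquad
\frac{E(U(t,\cdot))}{h(t)}=\frac{E(U(\cdot,p))}{h(p)} .
\]
The last number is the square of the Hilbert--Schmidt norm of $U^*\colon H^1(C',\RR)\to H^1(C,\RR)$.
\end{lemma}

\begin{proof}
For the first two equalities we may assume that $U$ is a prime divisor, of degree $e$ over $C$ and $e'$ over $C'$. Then $U(t,\cdot)$ consists of $e$ points of height $h(t)e'/e$, while $U(\cdot,p)$ consists of $e'$ points of height $h(p)e/e'$. For the rest, note that $U(t,\cdot)^*=t^*\circ U^*$, that $t^*$ multiplies inner products by $h(t)$, and that the transposed correspondence acts by the adjoint of $U^*$.
\end{proof}

\section{Divisors of small degree from a small Seshadri constant}

In this section $A$ is a simple abelian variety of dimension $g>\kappa$, and $L$ is an ample line bundle with $\rho\cdot\e(L)^2<\kappa$. Choose a non-constant map $\varphi\colon\Gamma\to A$ such that, with
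\[
Z=\varphi^{-1}(0),\qquad m=\deg Z,\qquad \ell=\deg\varphi^*L,
\]
one has $\rho\ell^2\leq\kappa m^2$. Note that $\ell\geq m$. The natural unit for everything that follows is
\[
\nu=m/g .
\]

As $A$ is simple, $\Gamma$ generates $A$, and $W=\varphi^*H^1(A,\RR)$ has dimension $2g$. Let $\Pi$ be the orthogonal projection of $\Hom(H^1(\Gamma,\RR),\sH)$ given by composing with the orthogonal projection onto $W$. For $p\in\Omega_\Gamma$, the square of the Hilbert--Schmidt norm of $\Pi p^*$ is $2g\,h(p)$.

\begin{proposition}\label{prop:short}
There is an integral correspondence $D$ on $\Gamma\times\Gamma$ such that the functions $D_q=D(\cdot,q)$, for $q\in\Omega_\Gamma$, have the following properties.
\begin{enumerate}
\item $|D_q|_1\leq\kappa\nu$ and $|D_q|_h\leq\kappa\nu\,h(q)$.
\item $\Pi D_q^*=D_q^*$, and $2m\nu\,h(q)\leq E(D_q)\leq2\kappa m\nu\,h(q)$.
\item Let $f$ be a sum of at most $k$ functions of the form $\pm D_q$, where $(k+1)\kappa<2g$. If $f(p)>0$, then
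\[
i(p,f^-)\geq\Big(1-\frac{\kappa}{2g}\Big)m\,h(p).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda$ be the line bundle $(\mathrm{pr}_1+\mathrm{pr}_2)^*L\otimes\mathrm{pr}_1^*L^{-1}\otimes\mathrm{pr}_2^*L^{-1}$ on $A\times A$, and put $\sM=(\varphi\times\varphi)^*\Lambda$. The bundle $\Lambda$ is trivial on $(\{0\}\times A)\cup(A\times\{0\})$. Hence $\sM$ is trivial on the inverse image of this scheme, which is the divisor
\[
\sZ=Z\times\Gamma+\Gamma\times Z .
\]
We fix a trivialization. Note also that $\sM$ has degree zero on the fibres of both projections.

\smallskip
\emph{Step 1: the self-intersection of $\sM$.}
Let $\pi\colon J\Gamma\to A$ be induced by $\varphi$, and let $\lambda\colon A\to\hat A$ be the polarization. Up to sign, $\sM$ acts on $H^1(\Gamma,\RR)$ as the endomorphism $\theta=\hat\pi\lambda\pi$ of $J\Gamma$. This endomorphism corresponds to the nef class $\pi^*L$. It is therefore self-adjoint and positive semidefinite on $H^1(\Gamma,\RR)$, with image $W$ and trace $2\ell$ (see \cite[Chapters~5 and~11]{BL}). Put $H=\frac12\tr\theta^2$, so that $\sM^2=-2H$.

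The non-zero eigenvalues of $\theta$ are those of the endomorphism $\theta'=\pi\hat\pi\lambda$ of $A$, which is fixed by the Rosati involution. Since $A$ is simple, $\QQ[\theta']$ is a field, and since it consists of symmetric elements, its degree is at most $\rho$. Each of the eigenvalues of $\theta'$ thus occurs at least $2g/\rho$ times, and so is at most $\rho\ell/g$. Together with the Cauchy--Schwarz inequality this gives $\ell^2/g\leq H\leq\rho\ell^2/g$, whence
\begin{equation}\label{eq:H}
m\nu\leq H\leq\kappa m\nu<m^2 .
\end{equation}

\smallskip
\emph{Step 2: an unstable bundle.}
Let $\sE\subseteq\sO\oplus\sM$ be the sheaf of pairs of sections that agree on $\sZ$. It is an extension
\[
0\to\sO(-\sZ)\to\sE\to\sM\to0,
\]
so $c_1(\sE)=\sM-\sZ$ and $c_2(\sE)=0$. Thus $c_1^2-4c_2=2m^2-2H>0$. By Bogomolov's theorem \cite{Bog} there is an invertible subsheaf $N\subseteq\sE$ such that $\zeta=2N-c_1(\sE)$ satisfies $\zeta^2\geq c_1^2-4c_2$ and has positive intersection with every ample class.

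Let $-d$ and $-d'$ be the degrees of $N$ on $\Gamma\times\{\mathrm{pt}\}$ and $\{\mathrm{pt}\}\times\Gamma$. We have $d,d'\geq0$, because $N$ maps non-trivially to $\sO$ or to $\sM$. The corresponding degrees of $\zeta$ are $m-2d$ and $m-2d'$, and they are non-negative. By the Hodge index theorem,
\[
2m^2-2H\leq\zeta^2\leq2(m-2d)(m-2d')\leq2m(m-2d).
\]
The same holds for $d'$, so by \eqref{eq:H}
\begin{equation}\label{eq:d}
d,\,d'\leq\frac{H}{2m}\leq\frac{\kappa\nu}{2}.
\end{equation}

Let $s\colon N\to\sO$ and $s'\colon N\to\sM$ be the two components of the inclusion. If one of them were zero, the other would vanish on $\sZ$, which is impossible as $d<m$. So $r=s'/s$ is a non-zero rational section of $\sM$. We define $D$ to be $\dv r$ with its fibre components removed.

The divisors of $s$ and $s'$ both have degrees $d$ and $d'$ on the fibres. Hence (1) follows from \eqref{eq:d} and Lemma~\ref{lem:transpose}. Since $D_q^*=\pm q^*\circ\theta$, we have $\Pi D_q^*=D_q^*$ and $E(D_q)=2H\,h(q)$, which gives (2).

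\smallskip
\emph{Step 3: zeros meet poles.}
Subtract from the coefficient of each point $z$ in $Z$ the order of vanishing of $s$ along $\{z\}\times\Gamma$, and let $Z'$ be the positive part of the result. Then
\[
\deg Z'\geq m-d\geq\Big(1-\frac{\kappa}{2g}\Big)m>kd .
\]
At the generic points of the scheme $Z'\times\Gamma$, the section $r$ is regular and restricts to $1$.

Let $f=\sum\pm D_{q_j}$ be as in (3). Choose $T$ such that the $q_j$ and all points in the supports of the $D_{q_j}$ are defined over $\CC(T)$. On $\Gamma\times T$ consider
\[
r_f=\prod_j(\mathrm{id}\times q_j)^*r^{\pm1}.
\]
It is a rational section of a line bundle that is trivialized on $Z'\times T$, and it equals $1$ at the generic points of $Z'\times T$. Write $\dv r_f=X-Y$, with $X$ and $Y$ effective and without common components, and write $r_f=s_X/s_Y$ accordingly. As $Z'\times T$ has no embedded points,
\begin{equation}\label{eq:agree}
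s_X=s_Y\quad\text{on }Z'\times T .
\end{equation}

Neither $X$ nor $Y$ contains a fibre $\Gamma\times\{\mathrm{pt}\}$. Indeed, if $X$ did, then by \eqref{eq:agree} the restriction of $Y$ to this fibre would contain $Z'$, although its degree is at most $kd$. The same argument applies to $Y$. Furthermore, components of the form $\{\mathrm{pt}\}\times T$ are disjoint from $Z'\times T$. Near $Z'\times T$, the divisor $Y$ is therefore the sum of the graphs of the points $p'$, with multiplicities $f^-(p')$.

If $f(p)>0$, then $s_X$ vanishes on the graph of $p$. By \eqref{eq:agree}, the restriction of $Y$ to this graph contains the divisor $p^*Z'$. Consequently $i(p,f^-)\geq\deg Z'\cdot h(p)$.
\end{proof}

\section{Weak limits of divisors}

We now fix $\kappa$ and a sequence of pairs $(A_n,L_n)$ as in Section~2, with $g_n\to\infty$. For each $n$ we choose a curve $\Gamma_n$ as above and take $\KK_0=\CC(\Gamma_n)$. The tautological point $q_0\in\Omega_{\Gamma_n}$ then has height one. As $n\to\infty$, the error terms in Lemma~\ref{lem:pairing} disappear after normalization. The aim of this section is to show that, in the limit, the class of a divisor controls the divisor itself.

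\subsection{The limit spaces}

Fix a non-principal ultrafilter on $\NN$. From now on we suppress the index $n$. A point, a function or a number is a sequence of such objects, and two sequences are identified if they agree for almost all $n$. The symbol $\lim$ and the words ``almost all'' refer to the ultrafilter, and ``bounded'' means bounded independently of $n$. Ordinary sequences of these objects will be indexed by $j$.

Let $\fH_n$ be the space $\Hom(H^1(\Gamma,\RR),\sH)$, with inner product $\ip{\cdot}{\cdot}_n$ equal to the Hilbert--Schmidt product divided by $m\nu$. Let $\fH$ be the Hilbert space of bounded sequences of vectors in the $\fH_n$ modulo null sequences, with inner product $\ip{\cdot}{\cdot}=\lim\ip{\cdot}{\cdot}_n$. It carries the orthogonal projection $\Pi$. We write $f$ instead of $f^*$ for the vector defined by a function $f$ on $\Omega_\Gamma$. Define the \emph{size}, the \emph{height} and the \emph{norm} of $f$ by
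\[
\sz(f)=\lim\frac{|f|_1}{\nu},\qquad
\hh(f)=\lim\frac{|f|_h}{\nu},\qquad
\|f\|^2=\lim\frac{E(f)}{m\nu},
\]
and let $\sL$ be the space of those $f$ for which all three are finite. We also need a version of the size that ignores points of vanishingly small height. The \emph{essential size} of $f$ is
\[
\es(f)=\sup_{R>0}\es_R(f),\qquad\text{where}\quad
\es_R(f)=\lim\frac1\nu\sum_p|f(p)|\min\{1,R\,h(p)\}.
\]
Thus $\es\leq\sz$ and $\es_R\leq R\,\hh$. Each of $\sz$, $\hh$, $\es$ is monotone and additive on non-negative functions.

Let $M_k$ be the set of sums of at most $k$ functions $\pm D_q$ with $h(q)\leq k$, and let $M=\bigcup_kM_k$. By Proposition~\ref{prop:short}, $M$ is a subgroup of $\sL$, and size, height and norm are uniformly bounded on each $M_k$.

For $p\in\Omega_\Gamma$ let $x_p\in\fH_n$ be the unit vector in the direction of $\Pi p$. Since $2g/(m\nu)=2/\nu^2$, we have
\begin{equation}\label{eq:Pi}
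\Pi f=\frac{\sqrt2}{\nu}\sum_pf(p)\,h(p)^{1/2}\,x_p .
\end{equation}

\begin{lemma}\label{lem:basic}
The space $\sL$ is closed under $\wedge$ and $\vee$, and the following hold for $f,f'\in\sL$.
\begin{enumerate}
\item The norms of $|f|$ and $f^+$ are at most $\|f\|$, and
\[
\|f\wedge f'\|^2+\|f\vee f'\|^2\leq\|f\|^2+\|f'\|^2 .
\]
\item If $f,f'\geq0$ have disjoint supports, then $\ip{f}{f'}\leq0$.
\item $\|\Pi f\|^2\leq2\,\es(f)\,\hh(f)$.
\item If $f\in M$, then $\Pi f=f$, and $\ip{f'}{f^-}\leq-\hh(f')$ whenever $0\leq f'\leq f^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
After division by $m\nu$, the products $|\cdot|_1|\cdot|_h$ in Lemma~\ref{lem:pairing} are $O(1/g)$. This gives (2), and shows that $|f|\in\sL$ has norm at most $\|f\|$. The rest of (1) follows because $f\vee f'$ and $f\wedge f'$ are equal to $\frac12(f+f'\pm|f-f'|)$.

For (3), split the sum \eqref{eq:Pi} according to the height. By Cauchy--Schwarz, the points with $h(p)\geq1/R$ contribute a vector of norm at most $(2\,\es_R(f)\hh(f))^{1/2}$. The others contribute at most $(2/R)^{1/2}\sz(f)$. Now let $R\to\infty$.

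Finally, (4) follows from Proposition~\ref{prop:short}(2),(3) and Lemma~\ref{lem:pairing}(1).
\end{proof}

Write $f\approx f'$ if $\hh(f-f')=0$. In that case $\es(f)=\es(f')$ and $\Pi f=\Pi f'$, although the norms of $f$ and $f'$ may differ. The completion of $\sL/{\approx}$ with respect to $\hh$ is a Banach lattice whose norm is additive on the positive cone. By Kakutani's theorem \cite{Kak} it is isometric, as a lattice, to a space $L^1(\mu)$.

We say that $f_j\to u$ \emph{locally} in $L^1(\mu)$ if $\hh(|f_j-u|\wedge v)\to0$ for every $v\geq0$ in $\sL$, and hence for every $v\geq0$ in $L^1(\mu)$. This is convergence in measure on sets of finite measure. By Fatou's lemma, a sequence that is bounded in $L^1(\mu)$ and locally Cauchy has a local limit in $L^1(\mu)$.

\begin{remark}\label{rem:diagonal}
We will use the usual diagonal argument for ultraproducts in the following form. Suppose that $f_j\in\sL$ converge in $L^1(\mu)$, and that their sizes and norms are bounded uniformly in $j$. Then the limit is represented by some $u\in\sL$ with
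\[
\|u^+\|^2+\|u^-\|^2\leq\limsup_j\big(\|f_j^+\|^2+\|f_j^-\|^2\big).
\]
One takes as the $n$-th term of $u$ the $n$-th term of $f_{j(n)}$, where $j(n)$ tends to infinity sufficiently slowly along the ultrafilter.
\end{remark}

\subsection{A truncation inequality}

Lemma~\ref{lem:basic}(4) bounds the height of an element of $M$ in terms of its norm. We need a localized form of this bound, and for that we truncate by a function of almost minimal norm. For $\psi\geq0$ write
\[
f_\psi=(-\psi)\vee(f\wedge\psi).
\]

\begin{lemma}\label{lem:truncation}
Let $v\in\sL$ be non-negative and let $\delta>0$. There is $\psi\in\sL$ with $\psi\geq v$ such that, for all $f\in M$,
\[
\|f_\psi^+\|^2+\|f_\psi^-\|^2+\hh(f_\psi)\leq\ip{f}{\Pi f_\psi}+\delta\,(\|f\|+\|v\|).
\]
\end{lemma}

\begin{proof}
Among the functions $\psi\in\sL$ with $\psi\geq v$, choose one such that $\|\psi\|^2$ is within $\delta^2$ of the infimum and $\|\psi\|\leq\|v\|$. For $w\geq0$ in $\sL$ and $c>0$ we then have $2c\ip{\psi}{w}+c^2\|w\|^2\geq-\delta^2$. Optimizing in $c$ gives
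\begin{equation}\label{eq:super}
\ip{\psi}{w}\geq-\delta\|w\| .
\end{equation}

Put $w_\pm=(\pm f-\psi)^+$, so that $f^\pm=f_\psi^\pm+w_\pm$. The function $\psi-f_\psi^\pm$ is non-negative and vanishes on the support of $w_\pm$. Hence Lemma~\ref{lem:basic}(2) gives
\[
\ip{f^\pm}{f_\psi^\pm}\geq\|f_\psi^\pm\|^2+\ip{w_\pm}{\psi}.
\]
By Lemma~\ref{lem:basic}(4), applied to $f$ and to $-f$, we also have $-\ip{f^\mp}{f_\psi^\pm}\geq\hh(f_\psi^\pm)$. The sum of these four inequalities is
\[
\ip{f}{f_\psi}\geq\|f_\psi^+\|^2+\|f_\psi^-\|^2+\hh(f_\psi)+\ip{w_++w_-}{\psi}.
\]
The function $w_++w_-=(|f|-\psi)^+$ has norm at most $\|f\|+\|v\|$ by Lemma~\ref{lem:basic}(1). We conclude by \eqref{eq:super} and the equality $\Pi f=f$.
\end{proof}

For $\psi\geq0$ in $\sL$, define a seminorm on $\fH$ by
\[
N_\psi(\gamma)=\sup\big\{|\ip{\gamma}{\Pi w}| : w\in\sL,\ |w|\leq\psi\big\}.
\]
For $v$, $\delta$ and $\psi$ as in Lemma~\ref{lem:truncation} we obtain
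\begin{equation}\label{eq:local}
\hh(|f|\wedge v)\leq N_\psi(f)+\delta\,(\|f\|+\|v\|)\qquad\text{for all }f\in M .
\end{equation}

\begin{lemma}\label{lem:compact}
If $\gamma_j\wto0$ weakly in $\fH$, then $N_\psi(\gamma_j)\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:Pi} and Cauchy--Schwarz, $N_\psi(\gamma)^2\leq2\,\hh(\psi)\,Q(\gamma)$, where
\[
Q(\gamma)=\lim\frac1\nu\sum_p\psi(p)\,\ip{\gamma}{x_p}_n^2 .
\]
A finite orthonormal system in $\fH$ can be represented by orthonormal systems in the $\fH_n$. Bessel's inequality then shows that the sum of the values of $Q$ on it is at most $\sz(\psi)$. So the non-negative quadratic form $Q$ has finite trace. It is therefore given by a compact operator, and $Q(\gamma_j)\to0$.
\end{proof}

\subsection{From classes to functions}

Let $\overline M_k\subseteq\fH$ be the set of weak limits of sequences in $M_k$, and let $\overline M=\bigcup_k\overline M_k$. The weak topology is metrizable on bounded separable subsets of $\fH$, so $\overline M_k$ is closed under weak limits of sequences. The group $\overline M$ is non-zero, since $\|D_{q_0}\|^2\geq2$.

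\begin{proposition}\label{prop:limit}
There is a homomorphism $\overline M\to\sL/{\approx}$, written $\gamma\mapsto u_\gamma$, with the following properties.
\begin{enumerate}
\item $u_f\approx f$ for $f\in M$. If $\gamma_j\in\overline M_k$ and $\gamma_j\wto\gamma$, then $u_{\gamma_j}\to u_\gamma$ locally.
\item $\Pi u_\gamma=\gamma$.
\item For every $\delta>0$ there is a representative $u$ of $u_\gamma$ with
\[
\|u^+\|^2+\|u^-\|^2+\hh(u)\leq\|\gamma\|^2+\delta .
\]
\item If $\gamma\neq0$, then $\hh(u_\gamma)>0$ and $\es(u_\gamma)\geq\frac12$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $f_j\in M_k$ converge weakly to $\gamma$. Apply \eqref{eq:local} and Lemma~\ref{lem:compact} to the differences $f_j-f_{j'}$ with $j,j'\to\infty$. As $\delta$ is arbitrary, the sequence $f_j$ is locally Cauchy. Let $u_\gamma\in L^1(\mu)$ be its local limit. The same argument shows that $u_\gamma$ depends only on $\gamma$, and it is clearly additive. Passing to the limit in \eqref{eq:local} gives
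\[
\hh(|u_\gamma|\wedge v)\leq N_\psi(\gamma)+\delta\,(c_k+\|v\|)\qquad\text{for all }\gamma\in\overline M_k,
\]
where $c_k$ is a bound for the norm on $M_k$. Applied to $\gamma_j-\gamma\in\overline M_{2k}$, this proves the continuity statement.

\smallskip
(2) We show at the same time that $u_\gamma$ is represented by an element of $\sL$. With $f_j$ as above, put $w_j=f_j-u_\gamma$. Given $N\geq3$, we can select successively $N$ of the $f_j$, which we call $f_1,\dots,f_N$, such that
\[
\hh(|w_j|\wedge|w_{j'}|)\leq N^{-5}
\quad\text{and}\quad
|\ip{f_j-\gamma}{f_{j'}-\gamma}|\leq N^{-1}
\qquad\text{for }j\neq j'.
\]
Their mean is within $O(N^{-1/2})$ of $\gamma$. Here and in the rest of this step, the implied constants depend only on $k$ and $\kappa$.

Let $f_{(1)}\geq\dots\geq f_{(N)}$ be the functions obtained by sorting the values of the $f_j$ at each point. Sorting amounts to repeatedly replacing two functions by their maximum and minimum. By Lemma~\ref{lem:basic}(1),
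\[
\sum_jf_{(j)}=\sum_jf_j,\qquad
\sum_j\sz(f_{(j)})=O(N),\qquad
\sum_j\|f_{(j)}\|^2=O(N).
\]
For $1<l<N$ we have
\[
|f_{(l)}-u_\gamma|\leq\sum_{j\neq j'}|w_j|\wedge|w_{j'}|,
\]
and so $\hh(f_{(l)}-u_\gamma)\leq N^{-3}$. By Lemma~\ref{lem:basic}(3), the vectors $\Pi f_{(l)}$ with $1<l<N$ are within $O(N^{-1})$ of each other. The two remaining vectors $\Pi f_{(1)}$ and $\Pi f_{(N)}$ have norm $O(N^{1/2})$, and $\sum\Pi f_{(j)}=\sum f_j$. It follows that $\|\Pi f_{(l)}-\gamma\|=O(N^{-1/2})$ for $1<l<N$.

Among these $f_{(l)}$ there is one, say $u_N$, whose size and norm are $O(1)$. As $N\to\infty$ we have $u_N\to u_\gamma$ in $L^1(\mu)$ and $\Pi u_N\to\gamma$. By Remark~\ref{rem:diagonal}, $u_\gamma$ is represented in $\sL$, and Lemma~\ref{lem:basic}(3) gives $\Pi u_\gamma=\gamma$.

\smallskip
(3) Take any representative $u'$ of $u_\gamma$, and apply Lemma~\ref{lem:truncation} to $v=|u'|$ and a small number $\delta'$. Since
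\[
|(f_j)_\psi-u'|\leq|f_j-u'|\wedge2\psi,
\]
the functions $(f_j)_\psi$ converge to $u_\gamma$ in $L^1(\mu)$. Their sizes are at most $\sz(\psi)$, so $\Pi(f_j)_\psi\to\gamma$ in norm by Lemma~\ref{lem:basic}(3). Hence $\ip{f_j}{\Pi(f_j)_\psi}\to\|\gamma\|^2$. The claim now follows from Lemma~\ref{lem:truncation} and Remark~\ref{rem:diagonal}.

\smallskip
(4) By (2), (3) and Lemma~\ref{lem:basic}(3), we have $\hh(u_\gamma)\leq\|\gamma\|^2\leq2\,\es(u_\gamma)\,\hh(u_\gamma)$.
\end{proof}

\section{Seshadri constants, stabilizers, and curves of small genus}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For every $\kappa>1$ there is a constant $K$ such that the following holds. If $A$ is a simple abelian variety of dimension $g$ with an ample line bundle $L$ satisfying $\rho\cdot\e(L)^2<\kappa$, then there is a curve $C$ such that
\begin{enumerate}
\item $A$ is a quotient of $JC$, and $g(C)\leq Kg$;
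\item there is an irreducible correspondence $B\neq\Delta$ on $C\times C$, of degree at most $K$ over each factor, with $B\cdot\Delta\geq g/K$;
\item $\e(\Theta_C)\leq K$.
\end{enumerate}
\end{theorem}

For fixed $g$ the statement is easy. The variety $A$ is isogenous to a principally polarized one, and a general complete intersection curve $C$ of members of $|3\Theta|$ has genus bounded in terms of $g$. Take a map $C\to\PP^1$ of degree at most $g(C)+1$. It is ramified, so some component $B\neq\Delta$ of $C\times_{\PP^1}C$ meets the diagonal. Finally, $\e(\Theta_C)^{g(C)}\leq g(C)!$.

Suppose therefore that the theorem fails for some $\kappa$, and let $(A_n,L_n)$ violate its conclusion with $K=n$. Then $g_n\to\infty$, and we are in the situation of Section~3, whose conventions we keep. We will show that the conclusion holds for almost all $n$ with a constant $K$ that is independent of $n$. This contradiction will prove the theorem.

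\subsection{A minimal class and its stabilizer}

Call a positive number \emph{moderate} if both it and its inverse are bounded. Let $\bG$ be the group of those $\sigma=(\sigma_n)$ for which $\chi(\sigma)$ is moderate. It acts on $\sL$, on $\fH$ and on $\overline M$. The action commutes with $\Pi$, preserves $\sz$ and $\es$, and multiplies $\hh$ and $\|\cdot\|^2$ by $\lim\chi(\sigma)$. By construction, $u_{\sigma\gamma}\approx\sigma u_\gamma$.

Fix a non-zero $\alpha\in\overline M$ with
\[
\es(u_\alpha)<\inf\big\{\es(u_\gamma):0\neq\gamma\in\overline M\big\}+\tfrac14 .
\]

\begin{lemma}\label{lem:rigid}
Let $\sigma_j\in\bG$ be such that the numbers $\lim\chi(\sigma_j)$ are bounded in $j$. If $\sigma_j\alpha\wto\beta\neq0$, then $\sigma_j\alpha=\beta$ for all large $j$.
\end{lemma}

\begin{proof}
All the vectors $\sigma_j\alpha$ lie in one $\overline M_k$, and hence so does $\beta$. Let $u$ represent $u_\beta$, and let $w_j$ represent $u_{\sigma_j\alpha-\beta}$. By Proposition~\ref{prop:limit}(1), $w_j\to0$ locally. For every $R$ we have
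\[
\es(|w_j|\wedge|u|)\leq R\,\hh(|w_j|\wedge|u|)+\es(u)-\es_R(u),
\]
so $\es(|w_j|\wedge|u|)\to0$. From $|w_j+u|\geq|w_j|+|u|-2(|w_j|\wedge|u|)$ and $\es(w_j+u)=\es(u_\alpha)$ we obtain
\[
\limsup_j\es(w_j)\leq\es(u_\alpha)-\es(u_\beta)<\tfrac14 .
\]
By Proposition~\ref{prop:limit}(4), $\sigma_j\alpha-\beta=0$ for large $j$.
\end{proof}

The lemma says in particular that the orbit of $\alpha$ is discrete. This allows us to turn approximate invariance into exact invariance.

\begin{proposition}\label{prop:invariant}
There are non-negative $a,b\in\sL$ such that
\begin{enumerate}
\item $\Pi(a-b)=\alpha$ and $\ip{a}{b}<0$;
\item if $\sigma\in\bG$ fixes $\alpha$, then $\sigma a=a$ and $\sigma b=b$ for almost all $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:limit}(3),(4), $u_\alpha$ has a representative $u$ with
\begin{equation}\label{eq:strict}
\|u^+\|^2+\|u^-\|^2<\|\alpha\|^2 .
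\end{equation}
For each $n$ and each $\sigma\in G$ put $\omega(\sigma)=|\sigma u-u|_h/\nu$. We have $\omega(\sigma)\geq|\chi(\sigma)-1|\cdot|u|_h/\nu$. So a sequence $\sigma$ with $\lim\omega(\sigma)\leq\hh(u)/2$ satisfies $\frac12\leq\lim\chi(\sigma)\leq\frac32$, and belongs to $\bG$.

We claim that there is a real number $\delta$ with $0<\delta<\hh(u)/2$ such that $\lim\omega(\sigma)\leq\delta$ implies $\lim\omega(\sigma)=0$. Otherwise there are $\sigma_j\in\bG$ for which $\hh(\sigma_ju-u)$ is positive and tends to zero. Then $\sigma_j\alpha\to\alpha$ by Lemma~\ref{lem:basic}(3), so $\sigma_j\alpha=\alpha$ for large $j$ by Lemma~\ref{lem:rigid}. This gives $\sigma_ju\approx u$, a contradiction.

For each $n$ let $S=\{\sigma\in G:\omega(\sigma)\leq\delta\}$. By the claim, $\lim\,(\sup_S\omega)=0$. Since
\[
\omega(\sigma\sigma')\leq\omega(\sigma)+\chi(\sigma)\omega(\sigma')
\qquad\text{and}\qquad
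\omega(\sigma^{-1})=\omega(\sigma)/\chi(\sigma),
\]
the set $S$ is a subgroup of $G$ for almost all $n$. The character $\chi$ is bounded on $S$, hence trivial, so $S$ preserves $|\cdot|_1$, $|\cdot|_h$ and $E$.

The orbit $Su$ is finite for almost all $n$. Indeed, for $\sigma\in S$ the supports of $\sigma u$ and $u$ meet. Thus $S$ is covered by finitely many sets of the form $\{\sigma:\sigma p=p'\}$. Each of them is a coset of $\Gal(\KK/\CC(p))$, and this group has finite orbits on $\Omega_\Gamma$.

Let $a$ and $b$ be the averages of $u'^+$ and $u'^-$ over all $u'\in Su$. They are $S$-invariant elements of $\sL$, with $\|a\|\leq\|u^+\|$, $\|b\|\leq\|u^-\|$ and $a-b\approx u$. Hence $\Pi(a-b)=\alpha$, and by \eqref{eq:strict}
\[
\|a-b\|^2\geq\|\alpha\|^2>\|a\|^2+\|b\|^2 .
\]
This proves (1). If $\sigma\alpha=\alpha$, then $\sigma u\approx u$, so $\sigma\in S$ for almost all $n$. This proves (2).
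\end{proof}

\subsection{Construction of the curve}

For each $n$, regard the non-empty level sets $\{a=c\}$ and $\{b=c\}$ with $c>0$ as $\KK$-points of symmetric powers of $\Gamma$. Their coordinates generate a subfield of $\KK$ that is finitely generated over $\CC$ and different from $\CC$.

\begin{definition}
Let $C$ be the curve with this function field, $t_0\in\Omega_C$ its tautological point, and $\tau=h(t_0)$.
\end{definition}

An element $\sigma\in G$ fixes $t_0$ if and only if it fixes both $a$ and $b$. So the formulas $a_{\sigma t_0}=\sigma a$ and $b_{\sigma t_0}=\sigma b$ define correspondences $a_t(p)$ and $b_t(p)$ between $C$ and $\Gamma$. From now on we write $u_t=a_t-b_t$.

We call $p\in\Omega_\Gamma$ \emph{moderate} if $h(p)$ is moderate, and $t\in\Omega_C$ \emph{moderate} if $h(t)/\tau$ is moderate. The moderate points $t$ form the orbit of $t_0$ under $\bG$. For $t=\sigma t_0$ put $\alpha_t=\Pi u_t=\sigma\alpha$. By Proposition~\ref{prop:invariant}(2),
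\begin{equation}\label{eq:injective}
\alpha_t=\alpha_{t'}\quad\text{implies}\quad t=t' .
\end{equation}

The next lemma shows that the vectors $\alpha_t$ detect only those values of a function that are of order $\nu/\tau$.

\begin{lemma}\label{lem:count}
Let $w\in\sL$ satisfy $\lim\frac\tau\nu w(p)=0$ for every moderate $p$. Then $\ip{\alpha_t}{\Pi w}=0$ for every moderate $t$.
\end{lemma}

\begin{proof}
Fix $0<\delta<1$. For each $n$, say that $t\in\Omega_C$ and $p\in\Omega_\Gamma$ are \emph{linked} if
\[
\delta\leq\frac{\tau\,h(p)}{h(t)}\leq\frac1\delta
\qquad\text{and}\qquad
|\ip{\Pi u_t}{x_p}_n|\geq\delta\,\|\Pi u_t\|_n .
\]
This relation is $G$-invariant.

We claim that the number $r$ of points $t$ linked to $q_0$ is bounded. Otherwise there are infinitely many distinct points $t_j$ linked to $q_0$. They satisfy $\delta\leq h(t_j)/\tau\leq1/\delta$ and
\[
|\ip{\alpha_{t_j}}{x_{q_0}}|\geq\delta^{3/2}\|\alpha\| .
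\]
So a subsequence of the $\alpha_{t_j}$ has a non-zero weak limit. By Lemma~\ref{lem:rigid} this subsequence is eventually constant, contrary to \eqref{eq:injective}.

The linked pairs thus form a correspondence. By Lemma~\ref{lem:transpose}, the heights of the points $p$ linked to a given $t$ add up to $r\,h(t)$. There are therefore at most $r\tau/\delta$ such points.

Now fix a moderate $t$. By \eqref{eq:Pi},
\[
|\ip{\alpha_t}{\Pi w}|\leq\lim\frac{\sqrt2}{\nu}\sum_p|w(p)|\,h(p)^{1/2}\,|\ip{\Pi u_t}{x_p}_n| .
\]
The points linked to $t$ contribute zero. This follows from the bound on their number and from the hypothesis, applied to a linked point at which $|w|$ is largest. The remaining points fall into three classes, and we estimate their contributions up to constants that depend on $t$ but not on $\delta$. Those with $h(p)<\delta h(t)/\tau$ contribute $O(\delta^{1/2}\sz(w))$. Those with $h(p)>h(t)/(\delta\tau)$ contribute $O(\delta^{1/2}\hh(w))$. Those that violate the second condition contribute $O(\delta\,\sz(w)^{1/2}\hh(w)^{1/2})$. Letting $\delta\to0$ finishes the proof.
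\end{proof}

We now pass from $\Gamma$ to $C$ by transposition. Let $\sV$ be the space of functions $w$ on $\Omega_C$ for which
\[
|w|_1,\qquad\frac{|w|_h}{\tau},\qquad\frac{E(w)}{g\tau}
\]
are bounded. By Lemma~\ref{lem:pairing}(2), it is closed under $\wedge$ and $\vee$. For $p\in\Omega_\Gamma$ put $a^p(t)=\frac\tau\nu a_t(p)$, define $b^p$ in the same way, and let $u^p=a^p-b^p$. Lemma~\ref{lem:transpose} and the equality $m\nu=g\nu^2$ give
\begin{equation}\label{eq:transposed}
|a^p|_1=\frac{|a|_h}{\nu},\qquad
\frac{|a^p|_h}{\tau}=h(p)\frac{|a|_1}{\nu},\qquad
\frac{E(a^p)}{g\tau}=h(p)\frac{E(a)}{m\nu},
\end{equation}
and likewise for $b^p$ and $u^p$. So these functions lie in $\sV$ when $p$ is moderate.

Since $E(t_0)=2g(C)\tau$, the genus bound that we want says precisely that $t_0\in\sV$. We will prove it by approximating $t_0$ with elements of $\sV$.

\begin{lemma}\label{lem:separate}
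There is a non-negative $w_0\in\sV$ with $w_0(t_0)=1$. For every moderate $t\neq t_0$ there is a non-negative $w_t\in\sV$ with $w_t(t_0)=1$ and $w_t(t)=0$.
\end{lemma}

\begin{proof}
We have $\ip{\alpha}{\Pi u_{t_0}}=\|\alpha\|^2\neq0$. By Lemma~\ref{lem:count} there is a moderate $p$ with $\lim u^p(t_0)\neq0$. Take $w_0=(u^p/u^p(t_0))^+$.

Given $t$, let $P\subseteq\RR^2$ be the span of the vectors $(\lim u^p(t_0),\lim u^p(t))$, for $p$ moderate. We claim that $(1,-1)\in P$. This is clear if $P=\RR^2$. Otherwise $P$ is spanned by a vector $(1,c)$. Then Lemma~\ref{lem:count} applies to $w=u_t-c\,u_{t_0}$, and shows that $\alpha_t-c\alpha$ is orthogonal to both $\alpha_t$ and $\alpha$. Hence $\alpha_t=c\alpha$, and $c\neq1$ by \eqref{eq:injective}.

On the other hand, the supremum of $|\lim u^p(t_0)|$ over all moderate $p$ is non-zero, and it is finite by \eqref{eq:transposed}. It does not change if $t_0$ is replaced by $t$, because $t\in\bG t_0$. So $|c|=1$, and the claim follows.

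Consequently, some linear combination $w$ of the $u^p$ has $\lim w(t_0)=1$ and $\lim w(t)=-1$. Take $w_t=(w/w(t_0))^+$.
\end{proof}

Let $w\in\sV$ be non-negative and let $\delta>0$. For each $n$, call $t\in\Omega_C$ a \emph{$\delta$-peak} of $w$ if $w(t)\geq\delta$ and $h(t)\geq\delta\tau$. There are at most $|w|_1/\delta$ such points, and their heights are at most $|w|_h/\delta$. Hence the $\delta$-peaks are given, for almost all $n$, by a finite list of moderate points.

\begin{lemma}\label{lem:peaks}
For every non-negative $w\in\sV$ there is a constant $c>0$ with the following property. If $\delta>0$, and if $w'$ satisfies $0\leq w'\leq w$ and vanishes at all $\delta$-peaks of $w$, then
\[
E(w')\leq c\,\tau\,(\delta\,g(C)+1).
\]
\end{lemma}

\begin{proof}
We have $\sum_tw'(t)^2h(t)\leq\delta|w|_h+\delta\tau|w|_1^2$. Now apply Lemma~\ref{lem:pairing}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
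(1) Since $\alpha\neq0$, the correspondence $u_t(p)$ acts non-trivially on $W$ for almost all $n$. One of its components therefore induces a non-zero homomorphism $JC\to J\Gamma\to A$. This is surjective, because $A$ is simple. In particular $g(C)\geq g$.

Let $w_0$ be as in Lemma~\ref{lem:separate}, let $c$ be its constant from Lemma~\ref{lem:peaks}, and put $\delta=1/c$. Let $w$ be the minimum of $w_0$ and the finitely many functions $w_t$, where $t$ runs over the $\delta$-peaks of $w_0$ other than $t_0$. Then $w\in\sV$ and $w(t_0)=1$. Write $w=t_0+w'$. The function $w'$ satisfies $0\leq w'\leq w_0$ and vanishes at all $\delta$-peaks of $w_0$. Hence
\[
\sqrt{2g(C)\,\tau}=\sqrt{E(t_0)}\leq\sqrt{E(w)}+\sqrt{E(w')}\leq O\big(\sqrt{g\tau}\big)+\sqrt{(g(C)+c)\,\tau}.
\]
It follows that $g(C)/g$ is bounded.

\smallskip
(2) By \eqref{eq:transposed} and Proposition~\ref{prop:invariant}(1),
\[
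\lim\frac{E(a^{q_0},b^{q_0})}{g\tau}=\ip{a}{b}<0 .
\]
Replace $a^{q_0}$ and $b^{q_0}$ by their restrictions to their respective $\delta$-peaks. By Lemma~\ref{lem:peaks} and part (1), this changes the left-hand side by $O(\delta^{1/2})$, so it stays negative when $\delta$ is small. There are finitely many peaks, and the values at them are bounded. We thus find moderate points $t,t'$ with
\[
\lim\frac{E(t,t')}{g\tau}<0 .
\]
In particular $t\neq t'$. Let $B\subseteq C\times C$ be the irreducible curve with generic point $(t,t')$, and let $e,e'$ be its degrees over the two factors. The triple $(e,e',B\cdot\Delta)$ is proportional to $(h(t),h(t'),i(t,t'))$. Hence $e'/e$ is moderate, and there is a constant $c'>0$ such that
\begin{equation}\label{eq:fixed}
B\cdot\Delta-e-e'\geq c'ge\qquad\text{for almost all }n.
\end{equation}

It remains to bound $e$. The adjunction formula, combined with the Hurwitz formula for the projection of degree $e'$, gives
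\[
B^2+(2g(C)-2)(e+e')\geq(2g(C)-2)\,e' .
\]
The Hodge index theorem gives
\[
B^2\leq2ee'-\frac{(B\cdot\Delta-e-e')^2}{2g(C)} .
\]
Together with \eqref{eq:fixed}, these inequalities yield
\[
\Big(\frac{c'^2g^2}{2g(C)}-\frac{2e'}{e}\Big)\,e\leq2g(C).
\]
Since $g(C)/g$ and $e'/e$ are bounded while $g\to\infty$, both $e$ and $e'$ are bounded.

\smallskip
(3) The difference map $C\times C\to JC$ contracts $\Delta$ to the origin, and the pull-back of $\Theta_C$ is numerically equivalent to $(g(C)-1)(F_1+F_2)+\Delta$, where $F_1$ and $F_2$ are the fibre classes. Restricting this map to the normalization of $B$, we find
\[
\e(\Theta_C)\leq1+\frac{(g(C)-1)(e+e')}{B\cdot\Delta}.
\]
The right-hand side is bounded by (1) and (2). This completes the proof.
\end{proof}

\section{Consequences and examples}

We first translate the main theorem into the language of infinitesimal Newton--Okounkov bodies.

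\begin{corollary}\label{cor:bodies}
Let $A$ be an abelian variety of dimension $g$ and Picard number one, and let $\xi>1$. Assume that every curve in $A$ has geometric genus greater than $K(\xi^2)\,g$. Then $\Delta_\xi^{-1}\subseteq\widetilde\Delta_{Y_\bullet}(L)$ for every ample line bundle $L$ and every infinitesimal flag $Y_\bullet$, and $kL$ separates $s$-jets at every point whenever $k\xi>g+s$.
\end{corollary}

\begin{proof}
The variety $A$ is simple. A surjection $JC\to A$ maps $C$ onto a curve of geometric genus at most $g(C)$, so Theorem~\ref{thm:main} gives $\e(L)\geq\xi$. By \cite[Theorem~C and Corollary~4.8]{KL}, $\e(L)$ is the size of the largest inverted standard simplex in $\widetilde\Delta_{Y_\bullet}(L)$, for every infinitesimal flag. Finally, by \cite[Proposition~4.9]{KL}, $K_A+kL$ separates $s$-jets as soon as the bodies of $kL$ contain an inverted standard simplex of size greater than $g+s$.
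\end{proof}

\begin{corollary}\label{cor:moduli}
Let $\mathcal S$ be an irreducible subvariety of a moduli space of polarized abelian varieties of dimension $g$. If the very general member of $\mathcal S$ is simple and satisfies $\rho\cdot\e^2<\kappa$, then $\dim\mathcal S\leq3K(\kappa)\,g$.
\end{corollary}

\begin{proof}
Let $k\subset\CC$ be a countable algebraically closed field over which $\mathcal S$ is defined. Choose a member $(A,L)$ that is generic over $k$ and satisfies the hypothesis, and let $C$ be the curve given by Theorem~\ref{thm:main}. It is defined over an algebraically closed extension $k'$ of $k$ of transcendence degree at most $3g(C)$. Every quotient of $JC$ is defined over $k'$, and so is every polarization of such a quotient. Therefore $\dim\mathcal S\leq3g(C)$.
\end{proof}

We close with two examples, which concern the order of growth in Corollary~\ref{cor:moduli} and the hypothesis that $A$ be simple.

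\begin{example}[Linear growth is optimal]
A very general hyperelliptic Jacobian of dimension $g\geq2$ has Picard number one, and its Seshadri constant is less than $2$ by \cite{Laz}. These Jacobians depend on $2g-1$ moduli, so the bound in Corollary~\ref{cor:moduli} has the right order. In this case one can take for $B$ the graph of the hyperelliptic involution, which meets the diagonal in $2g+2$ points.
\end{example}

\begin{example}[Simplicity is needed]
Let $A$ be the product of an elliptic curve and a very general principally polarized abelian variety of dimension $g-1$, with the product polarization. Then $\rho=2$ and $\e=1$. The counting argument in the proof of Corollary~\ref{cor:moduli} shows that a Jacobian dominating $A$ has dimension at least $g(g-1)/6$. So the conclusion of Theorem~\ref{thm:main} fails for these varieties when $g$ is large.
\end{example}

\end{document}
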